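\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\bh}{\mathbf h}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}

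\begin{document}

\title[Intermittency for the stochastic Navier--Stokes equations]
{Complex singularities, intermittency and non-Gaussianity of the law
for the stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations on the two and three dimensional torus,
driven by a Gaussian noise which is white in time and analytic in space. The
noise may act on finitely many Fourier modes, and the viscosity is arbitrary.
We prove that the solution almost surely has complex singularities, and that its
energy spectrum obeys exponential bounds from above and from below, in
probability. The rate of decay is random and is arbitrarily small with positive
probability. It follows that the flatness of the small scales tends to infinity,
as Kraichnan predicted in 1967, and that the law of the solution is not
absolutely continuous with respect to any Gaussian measure. The results hold at
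every positive time in dimension two, at almost every time for Leray solutions
in dimension three, and for stationary solutions in both cases.
\end{abstract}

\maketitle

\section{Introduction}

Finite dimensional functionals of a randomly forced fluid often have a density.
Ferrario and Zanella \cite{FZ} proved this for the value at a point of the two
dimensional vorticity. Finite dimensional projections were treated by Mattingly
and Pardoux \cite{MP} in dimension two, and by Debussche and Romito \cite{DR} in
dimension three. For the law of the whole field there is no Lebesgue measure,
and one asks instead for a density with respect to a Gaussian measure (see the
introduction of \cite{DR}). Mattingly and Suidan \cite{MS} obtained such a
density for the hyperviscous equations. Recently Coe, Hairer and Tolomeo
\cite{CHT} did so for the two dimensional Navier--Stokes equations, with the
power law covariances considered in \cite{FZ}. For a different comparison with
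the linear dynamics, in which the randomness is in the initial datum, see
\cite{NT}.

A noise with a power law spectrum drives the small scales directly. In the
theory of turbulence the force acts on the large scales, and the small ones are
produced by the nonlinearity. For this situation Kraichnan predicted that the
spectrum decays exponentially in the far dissipation range \cite{K59}. He later
argued that fluctuations of the rate of decay make the very small scales
strongly intermittent, even at low Reynolds number \cite{K67}. Frisch and Morf
\cite{FM} explained this intermittency by singularities in the complex domain
(see also \cite[Chapter 8]{Fr}). Exponential \emph{upper} bounds follow from the
analyticity of the solution, proved in \cite{FT} for the deterministic equations
and in \cite{BKL,Ma} for the stochastic ones. They do not exclude that the
solution is an entire function, as it is when the dissipation grows
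exponentially with the wavenumber \cite{BFPRT}. Li and Sinai \cite{LS}
constructed complex valued solutions on $\bR^3$ which blow up. We know of no
published exponential lower bound, and of no published proof of this
intermittency, for the randomly forced Navier--Stokes equations. In this paper
we prove both, and we deduce that a Gaussian reference measure does not exist.

Let $D=(\bR/2\pi\bZ)^d$ with $d\in\{2,3\}$. The velocity $v$ has zero mean and
solves
\begin{equation}\label{NS}
\begin{cases}
{\rm d}v+\big((v\cdot\nabla)v-\nu\Delta v+\nabla \pi\big)\dd t={\rm d}W,\\
\nabla\cdot v=0,
\end{cases}
\qquad W(t)=\sum_{j\ge1}g_j\beta_j(t).
\end{equation}
A rescaling of time and amplitude reduces any $\nu>0$ to $\nu=1$, which we assume
from now on. Our hypotheses (H1) and (H2) are given in Subsection \ref{forcing}.
The first says that the noise is analytic in space. The second is the condition
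of Hairer and Mattingly \cite{HM} on the forced modes. In dimension two it is
enough to force the four modes $\pm(1,0)$, $\pm(1,1)$. Nondegenerate covariances
such as $Q=e^{\Delta}$ are allowed too.

In dimension three a solution is any Leray martingale solution, and no
regularity is assumed. We say that a time $t>0$ is \emph{regular} if
$\limsup_{s\uparrow t}\|\nabla v(s)\|_{L^2}<\infty$ almost surely. In dimension
two every $t>0$ is regular. In dimension three almost every $t$ is regular, and
every $t>0$ is if the solution is stationary. In particular, our results apply
to the invariant measure of the two dimensional equations.

For a field $v=\sum_k\hat v_ke^{ik\cdot x}$ and an integer $K\ge1$ we set
\[
E_K(v)=\sum_{|k|>K}|\hat v_k|^2,\qquad
\rho(v)=\liminf_{K\to\infty}\frac{-\log E_K(v)}{2K}\in[0,\infty].
\]
Thus $\rho(v)$ is the radius of the largest tube $\{|\Im x|<\rho\}$ to which $v$
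extends holomorphically. When it is finite, $v$ has a complex singularity.

The first half of the proof is deterministic. The classical Jeffery--Hamel flow
with stream function $6x_2/x_1$ is a steady solution with a pole. We solve the
equations sideways, with $x_1$ as the evolution variable, along a circle around
this pole. The integral of the velocity along the circle does not vanish, and
this property is stable under perturbations. We approximate the Jeffery--Hamel
flow, in the complex domain, by real periodic solutions. This gives an open set
of initial data which produce complex singularities, and the set can be reached
by a suitable path of the noise.

The second half passes from one path to almost every path. The function
$\log E_K$ is plurisubharmonic in the forcing. We join the given path to
Brownian paths by holomorphic curves, whose points have laws equivalent to the
Wiener measure along a real segment. A Harnack inequality on these curves
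transfers the lower bound.

Here are our two theorems.

\begin{theorem}\label{spectrum_thm}
Assume {\rm(H1)} and {\rm(H2)}. Let $v$ be a solution to \eqref{NS} and let $t$
be a regular time. Then:
\begin{enumerate}[label={\rm(\roman*)}]
\item $0<\rho(v(t))<\infty$ almost surely, and
\[
\lim_{M\to\infty}\ \liminf_{K\to\infty}\
\bP\big(e^{-MK}\le E_K(v(t))\le e^{-K/M}\big)=1;
\]
\item for every $r>0$ we have $\bP(\rho(v(t))\le r)>0$ and
\[
\liminf_{K\to\infty}\ \bP\big(E_K(v(t))\ge e^{-rK}\big)>0.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{law_thm}
Under the same assumptions the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item The law of $v(t)$ is not absolutely continuous with respect to any
Gaussian measure, nor with respect to any probability measure with independent
Fourier modes.
\item Suppose that {\rm(H1)} holds for every $a>0$, as it does when finitely many
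modes are forced. Then the law of $v(t)$ is singular with respect to the
transition probabilities and the invariant measure of the linear stochastic
Stokes equation.
\item Suppose that $\bE\|v(t)\|_{L^2}^2<\infty$, and write $E_K=E_K(v(t))$. As
$K\to\infty$,
\[
\frac1K\log\bE E_K\to0,\qquad
\frac{E_K}{\bE E_K}\to0\quad\text{a.s.},\qquad
\frac{\bE[E_K^2]}{(\bE E_K)^2}\to\infty .
\]
\end{enumerate}
\end{theorem}

Thus almost every realization has an exponentially decaying spectrum, while the
mean spectrum decays more slowly than any exponential. The last ratio in (iii)
is at most $3$ for a Gaussian field. By Jensen's inequality it is a lower bound
for the flatness $\langle|v^{>K}|^4\rangle/\langle|v^{>K}|^2\rangle^2$ of the
high-pass filtered velocity, where the brackets average over space and over the
noise. Divergence of this flatness is the definition of intermittency used in
\cite[Chapter 8]{Fr}.

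\begin{remark}
The theorems concern the limit $K\to\infty$ at fixed viscosity, and say nothing
about the inertial range. We do not prove that the law of $v(t)$ is singular with
respect to every Gaussian measure. Hypothesis {\rm(H2)} cannot be dropped: if
$d=2$ and all the forced modes have the same length, the solution starting from
rest is a Gaussian trigonometric polynomial.
\end{remark}

Section \ref{setting} contains the function spaces, the hypotheses and a
controllability statement. Section \ref{lemmas} collects three auxiliary lemmas.
The solutions with complex singularities are constructed in Section
\ref{singular}. The probabilistic argument and the proofs of the two theorems
are in Section \ref{wiener}. The controllability statement is proved in Appendix
\ref{appendix}.

\smallskip
{\small Notation. The letter $C$ stands for a positive constant whose value is
not kept track of. We use the convention $\log0=-\infty$.}

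\section{Mathematical setting}\label{setting}

\subsection{Weighted spaces}
All periodic fields have zero mean and zero divergence. Let $H$ and $V$ be the
spaces of real fields with norms $\|v\|_H^2=\sum|\hat v_k|^2$ and
$\|v\|_V^2=\sum|k|^2|\hat v_k|^2$. Given a seminorm $p$ on $\bR^d$, we set, for
complex fields,
\[
\|v\|_p^2=\sum_k|k|^2e^{2p(k)}|\hat v_k|^2 .
\]
The space corresponding to $p(k)=a|k|$ is denoted by $V^a$, so that $V^0$ is the
complexification of $V$. For $k\in\bZ^d\setminus\{0\}$, let $\cE_k$ be the space
of real fields with frequencies $\pm k$.

Let $B(u,v)$ be the Leray projection of $(u\cdot\nabla)v$, and let
$\tilde B(u,v)=B(u,v)+B(v,u)$. For $d\le3$ the product is continuous from
$H^1\times H^1$ to $H^{1/2}$. We apply this to the functions with Fourier
coefficients $e^{p(k)}|\hat u_k|$ and $e^{p(k)}|\hat v_k|$. Since $p$ is
subadditive, we obtain
\begin{equation}\label{bilinear}
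\sum_k|k|^{-1}e^{2p(k)}\big|\widehat{B(u,v)}_k\big|^2\le C\|u\|_p^2\|v\|_p^2,
\end{equation}
where $C$ does not depend on $p$.

\subsection{The noise and the solutions}\label{forcing}
The $\beta_j$ are independent standard Brownian motions with respect to a
filtration $(\mathcal F_t)$. The $g_j$ are finitely or countably many nonzero real
fields. We assume the following.
\begin{enumerate}[label=(H\arabic*)]
\item There is $a>0$ such that $\sum_j j\,\|g_j\|_{V^a}<\infty$.
\item There is a finite symmetric set $Z\subset\bZ^d\setminus\{0\}$, which
generates the group $\bZ^d$ and contains two vectors of different lengths, such
that $\cE_Z:=\sum_{k\in Z}\cE_k$ is contained in the span of $g_1,\dots,g_J$ for
some $J$.
\end{enumerate}
For $d=3$ one can take $Z=\{\pm(1,0,0),\pm(1,1,0),\pm(1,1,1)\}$.

Let $\mathcal C_T$ be the complex Banach space of continuous paths
$w:[0,T]\to V^a$ with $w(0)=0$, endowed with the supremum norm $\|w\|_\infty$.
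We set
\[
z_w(t)=w(t)+\int_0^t\Delta e^{(t-s)\Delta}w(s)\dd s,\qquad
\cB(u,v)(t)=\int_0^te^{(t-s)\Delta}B(u(s),v(s))\dd s .
\]
The map $w\mapsto z_w$ is bounded from $\mathcal C_T$ to $C([0,T];V^{a/2})$. A
\emph{strong solution} with datum $v_0$ and forcing path $w$ is a function
$v\in C([0,T];V^0)$ such that
\begin{equation}\label{mild}
v+\cB(v,v)=e^{t\Delta}v_0+z_w .
\end{equation}
It is unique, by \eqref{bilinear} and Gronwall's lemma.

\begin{definition}
A solution to \eqref{NS} is an adapted process $v$, with paths weakly continuous
in $H$ and locally square integrable in $V$, which satisfies \eqref{NS} in the
sense of distributions. If $d=3$ we also require that $u=v-z_W$ satisfies, for
almost every $s$, almost surely and for all $t\ge s$,
\[
\tfrac12\|u(t)\|_H^2+\int_s^t\|u\|_V^2\le
\tfrac12\|u(s)\|_H^2+\int_s^t\langle B(v,u),z_W\rangle_H .
\]
\end{definition}

For the existence of such solutions when $d=3$, see \cite{Ro}. We use the
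definition only through the weak--strong uniqueness theorem \cite{Se}, applied
pathwise to $u$. It gives the following property.
\begin{itemize}
\item[(WS)] For almost every $s$, almost surely, $v(s)\in V$ and $v(s+\cdot)$
coincides with the strong solution with datum $v(s)$ and forcing path
$W(s+\cdot)-W(s)$, as long as the latter exists.
\end{itemize}

We can now justify the claims on regular times. If $d=2$, real strong solutions
are global, so every $t>0$ is regular. If $d=3$, then by (WS), local existence
(Lemma \ref{local}) and Fubini's theorem, almost surely almost every $s$ is the
left endpoint of an interval on which $v$ is bounded in $V$. All but countably
many of these points $s$ are interior to another such interval. Hence almost
every time is regular. For a stationary solution the property does not depend
on the time.

\subsection{Controllability}
Let $\cL_T$ be the real Hilbert space of paths $h\in H^1(0,T;\cE_Z)$ with
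$h(0)=0$. We call its elements controls. Approximate controllability by finitely
many modes is due to Agrachev and Sarychev \cite{AS} for $d=2$ and to Shirikyan
\cite{Sh} for $d=3$. We need to know, in addition, that the control can be
deformed to zero without meeting a blow-up.

\begin{proposition}\label{control}
Let $g\in V$, let $\cK\subset V$ be compact and let $\eta>0$. There exist
$\tau\in(0,\eta]$ and a continuous curve $[0,1]\ni s\mapsto h_s\in\cL_\tau$, with
$h_0=0$, having the following property. For all $v_0\in\cK$ and $s\in[0,1]$, the
strong solution with datum $v_0$ and forcing path $h_s$ exists on $[0,\tau]$, and
$\|v(\tau)-v_0-sg\|_V\le\eta$.
\end{proposition}

The proof is given in Appendix \ref{appendix}.

\section{Auxiliary lemmas}\label{lemmas}

We use time dependent weights, as in \cite{FT}. Let $S$ be either the interval
$[0,T]$ or the sector $\{|t|\le T,\ |\arg t|\le\pi/4\}$. Let $p$ be a seminorm
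and let $\theta:[0,T]\to[0,1]$ be Lipschitz. We denote by $X=X(S,\theta,p)$ the
Banach space of continuous functions $u:S\to V^0$, holomorphic in the interior of
$S$ when $S$ is a sector, such that
\[
\|u\|_X=\sup_{t\in S}\|u(t)\|_{\theta(|t|)p}<\infty .
\]
For complex $t$, the integral defining $\cB$ is taken along the segment $[0,t]$.
For $s$ on this segment we have
\[
\big(\theta(|t|)-\theta(|s|)\big)p(k)-\Re(t-s)|k|^2\le C-\tfrac12|t-s||k|^2,
\]
with $C=0$ if $\theta$ is constant. Together with \eqref{bilinear}, this gives
\begin{equation}\label{volterra}
\|\cB(u,v)(t)\|_{\theta(|t|)p}\le C_1\int_0^t|t-s|^{-3/4}
\|u(s)\|_{\theta(|s|)p}\|v(s)\|_{\theta(|s|)p}\,|{\rm d}s| .
\end{equation}
If $\theta\equiv1$, then $C_1$ does not depend on $p$. If $\theta(0)=0$, we also
have $\|e^{t\Delta}v_0\|_X\le C\|v_0\|_{V^0}$. These facts, and the next lemma,
hold on a torus of any side length.

\begin{lemma}\label{perturbation}
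Let $u\in X$ with $\|u\|_X\le M$, and let $f_0=u+\cB(u,u)$. There are
$\delta,C>0$, depending only on $M$, $T$ and $C_1$, such that for
$\|f-f_0\|_X<\delta$ the equation $v+\cB(v,v)=f$ has a solution $v\in X$. It is
holomorphic in $f$ and satisfies $\|v-u\|_X\le C\|f-f_0\|_X$.
\end{lemma}

\begin{proof}
The equation for $y=v-u$ is
\[
y+\cB(u,y)+\cB(y,u)+\cB(y,y)=f-f_0 .
\]
Insert the factor $e^{-\Lambda|t|}$ in the norm of $X$. By \eqref{volterra}, the
map $y\mapsto\cB(u,y)+\cB(y,u)$ then has norm at most $CC_1M\Lambda^{-1/4}$, which
is less than $1/2$ for large $\Lambda$. The contraction principle on a small
ball gives the result.
\end{proof}

In particular, the set of $(v_0,w)\in V^0\times\mathcal C_T$ for which the strong
solution exists on $[0,T]$ is open, and the solution is a holomorphic function
on this set.

\begin{lemma}\label{local}
For every $R>0$ there are $T_R\in(0,1]$ and $C_R$ with the following property.
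If $\|v_0\|_V\le R$, $T\le T_R$ and $w\in\mathcal C_T$ satisfies
$\|w\|_\infty\le10$, then the strong solution exists on $[0,T]$ and
$\|v(t)\|_{V^{at/2}}\le C_R$.
\end{lemma}

\begin{proof}
Take $S=[0,T]$, $\theta(t)=t$ and $p(k)=a|k|/2$. The right hand side of
\eqref{mild} is bounded in $X$ by $C(R+1)$, and $\cB$ has norm at most
$CT^{1/4}$. The contraction principle applies when $T$ is small.
\end{proof}

The last lemma is a standard weak Harnack inequality.

\begin{lemma}\label{harnack}
Let $\Omega\subset\bC$ be a domain containing $[0,2]$. There is a constant
$C_\Omega$ such that every subharmonic function $\varphi\le0$ on $\Omega$
satisfies
\[
\int_0^2|\varphi(s)|\dd s\le C_\Omega|\varphi(0)| .
\]
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is bounded and that $\varphi(0)>-\infty$. By the Riesz
representation, $-\varphi$ is the sum of a nonnegative harmonic function and a
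Green potential $\int G(\cdot,z)\,\mu({\rm d}z)$. Harnack's inequality applies to
the first term. It remains to show that $\int_0^2G(s,z)\dd s\le CG(0,z)$ for all
$z\in\Omega$. Fix a compact connected neighbourhood of $[0,2]$ in $\Omega$. For $z$
in this neighbourhood, the integral is bounded above and $G(0,z)$ is bounded
below. For the other $z$, we apply Harnack's inequality to $G(\cdot,z)$.
\end{proof}

We write $C_*$ for the constant of the half-plane $\Omega_*=\{\Re\zeta>-1/4\}$.

\section{Solutions with complex singularities}\label{singular}

Until Subsection \ref{goodcontrols} we consider the equations without forcing. A
planar flow is also regarded as a three dimensional flow which does not depend
on $x_3$. For $v=(-\partial_2\psi,\partial_1\psi,0)$ the vorticity equation reads
\begin{equation}\label{stream}
\partial_t\Delta\psi+\partial_1\psi\,\partial_2\Delta\psi
-\partial_2\psi\,\partial_1\Delta\psi=\Delta^2\psi .
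\end{equation}
The function $\psi^*=6x_2/x_1$ is a steady solution, both sides being equal to
$144x_2/x_1^5$. Its velocity is
\[
v^*=\Big(-\frac6{x_1},\,-\frac{6x_2}{x_1^2},\,0\Big).
\]

\subsection{Continuation around the pole}
We fix $t_0=1/800$ and set $\Gamma(\zeta)=5ie^{i\zeta}$. As $\zeta$ runs over
$[0,2\pi]$, the point $\Gamma(\zeta)$ turns once around the origin.

\begin{lemma}\label{sideways}
There are absolute constants $r_0,\delta_0>0$ with the following property. Let
$v$ be a holomorphic solution of the unforced equations on the polydisc
\[
\cD=\{|t-t_0|<t_0/2,\ |x_1-5i|<1,\ |x_2|<2r_0,\ |x_3|<2r_0\},
\]
with $\sup_\cD|v-v^*|\le\delta_0$. Then $G(\zeta)=v_1(t_0,\Gamma(\zeta),0,0)$,
defined near $\zeta=0$, extends holomorphically to the disc $|\zeta|<8$, and there
$|G+6/\Gamma|\le1$. In particular
\begin{equation}\label{period}
\Big|\int_0^{2\pi}G(\zeta)\Gamma'(\zeta)\dd\zeta\Big|\ge12\pi-10\pi=2\pi .
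\end{equation}
\end{lemma}

\begin{proof}
The velocity and the vorticity $\xi=\curl v$ satisfy
\[
\Delta v=-\curl\xi,\qquad
\Delta\xi=\partial_t\xi+(v\cdot\nabla)\xi-(\xi\cdot\nabla)v .
\]
The right hand sides are of first order. We use the variables $\zeta$ and
$y=(y_1,y_2,y_3)$ given by $x_1=\Gamma(\zeta)$, $t=t_0+t_0y_1/(4r_0)$, $x_2=y_2$,
$x_3=y_3$. Here $\Gamma$ and $\Gamma'$ never vanish, and
$\partial_\zeta^2=\Gamma'^2\partial_1^2+i\partial_\zeta$. Hence
$Y=(v-v^*,\,\xi-\curl v^*)$ solves, near the origin,
\begin{equation}\label{CK}
\partial_\zeta^2Y=-\Gamma'^2(\partial_{y_2}^2+\partial_{y_3}^2)Y
+\mathcal R(Y,\partial_\zeta Y,\nabla_yY),
\end{equation}
where $\mathcal R$ is a polynomial of degree two without constant term, whose
coefficients are entire functions of $(\zeta,y)$.

We solve \eqref{CK} in an algebra of the kind used for Cauchy--Kovalevskaya
problems in \cite{Wa}. Let $\mathcal A$ be the space of power series
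$f=\sum f_{j,\alpha}\zeta^jy^\alpha$ with
\[
\|f\|=\sum_{j,\alpha}|f_{j,\alpha}|\binom{j+|\alpha|}{j}^{-1}8^jr_0^{|\alpha|}<\infty .
\]
It is a Banach algebra, because
$\binom{j+n}{j}\binom{j'+n'}{j'}\le\binom{j+j'+n+n'}{j+j'}$. It contains all entire
functions. Let $I$ denote integration in $\zeta$ from $0$. The operator
$I\partial_{y_l}$ multiplies the norm of the monomial $\zeta^jy^\alpha$ by at most
$8/r_0$. The operator $I$ multiplies it by $8/(j+|\alpha|+1)$, and is therefore
compact on $\mathcal A$. Since $\|\Gamma'^2\|$ does not depend on $r_0$, we can fix
$r_0$ so that
\[
\mathcal T_1=-\Gamma'^2\big((I\partial_{y_2})^2+(I\partial_{y_3})^2\big)
\]
has norm at most $1/2$.

Let $Y^0=Y|_{\zeta=0}+\zeta\,\partial_\zeta Y|_{\zeta=0}$. By Cauchy's estimates,
$Y^0$ and its derivatives of order at most two have norm at most $C\delta_0$. We
look for a solution of \eqref{CK} in the form $Y^0+I^2f$, where the components of
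$f$ belong to $\mathcal A$. This is a polynomial equation in $f$ and in the
derivatives of $Y^0$. It holds for $f=0$ and $Y^0=0$, and its derivative in $f$
at this point is $1-\mathcal T_1-\mathcal T_2$. The operator $\mathcal T_2$ is a
combination of $I^2$, $I$ and $(I\partial_{y_l})I$ with coefficients in
$\mathcal A$, so it is compact. Hence $1-\mathcal T_1-\mathcal T_2$ is a Fredholm
operator of index zero. It is injective, because $\mathcal T_1$ and
$\mathcal T_2$ raise the order of vanishing in $\zeta$. Thus it is invertible. For
small $\delta_0$, the implicit function theorem gives a solution with
$\|f\|\le C\delta_0$.

Equation \eqref{CK} determines recursively all the coefficients of a formal
solution from $Y^0$. Therefore $Y^0+I^2f$ is the Taylor series of $Y$. At $y=0$
this series converges for $|\zeta|\le8$, and its sum is bounded by $C\delta_0$. We
take $\delta_0$ so small that this bound is at most $1$. Finally
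$\int_0^{2\pi}6\Gamma'/\Gamma=12\pi i$ and $|\Gamma'|=5$ on $[0,2\pi]$, which gives
\eqref{period}.
\end{proof}

\subsection{Periodic approximations}
When all the frequencies of a flow lie in a half-plane, its Fourier coefficients
can be computed recursively. This structure is used in \cite{PMFB} for the Euler
equations, and one-sided supports also appear in \cite{LS}. We use it to
approximate $v^*$.

\begin{lemma}\label{onesided}
There exist $\eps>0$, $\lambda_0\ge2r_0+2$ and a complex solution
$\psi=\sum_\kappa\hat\psi_\kappa(t)e^{i\kappa\cdot x}$ of \eqref{stream} with the
following properties. Its frequencies satisfy $\kappa\in\lambda_0^{-1}\bZ^2$ and
$\kappa_1\ge\eps$. Its coefficients are entire in $t$, and
\begin{equation}\label{coeff}
|\hat\psi_\kappa(t)|\le Ce^{2\kappa_1-\lambda_0|\kappa_2|}
\qquad\text{for } |t|\le2t_0,\ \Re t\ge0 .
\end{equation}
Its velocity $u$ satisfies $\sup_\cD|u-v^*|\le\delta_0/3$.
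\end{lemma}

\begin{proof}
\emph{Step 1: the recursion.} Let $q\ge1$ be an integer. We consider the integer
pairs $k=(n,m)$ with $n\ge1$ and $|m|\le n$, and we set $\mu_k=n^2+m^2/q^2$. We
define $c_k(t)$ by
\begin{equation}\label{recursion}
\dot c_k+\mu_kc_k=\sum_{k'+k''=k}(n'm''-m'n'')\frac{\mu_{k''}}{\mu_k}\,c_{k'}c_{k''},
\end{equation}
with $c_{n,\pm1}(0)=\mp3$ and $c_{n,m}(0)=0$ for the other $m$. The system is
triangular in $n$. Hence each $c_k$ is entire in $t$ and has a locally uniform
limit as $q\to\infty$. By uniqueness, $c_{n,-m}=-c_{n,m}$. For $0<\eps\le1$,
\eqref{recursion} is the Fourier form of \eqref{stream} for the series
\[
\psi^{q,\eps}=q\sum_kc_k(\eps^2t)\,e^{i\eps(nx_1+mx_2/q)}
=iq\sum_kc_k(\eps^2t)\,e^{i\eps nx_1}\sin(\eps mx_2/q).
\]

\emph{Step 2: a bound uniform in $q$ and $\eps$.} Let $\ell_k=\eps n+|m|$. For
$k=k'+k''$ we have
\[
\ell_k\le\ell_{k'}+\ell_{k''},\qquad \mu_{k''}\le2\mu_k,\qquad
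|n'm''-m'n''|\le\eps^{-1}\ell_{k'}\ell_{k''} .
\]
Fix $N$ and $|\alpha|\le\pi/2$. For $0\le s\le2t_0=1/400$ and $j=1,2$, set
\[
A_j(s)=\eps\sum_{k:\,n\le N}\ell_k^j\,e^{(2-400s)\ell_k-3\eps n}\,
|c_k(\eps^2se^{i\alpha})| .
\]
The linear term in \eqref{recursion} does not increase $|c_k|$ along this ray.
Therefore $A_1'\le(4A_1-400)A_2$ almost everywhere. Moreover
\[
A_1(0)\le6e^2\eps\sum_{n\ge1}(1+\eps n)e^{-\eps n}\le12e^2<100 .
\]
Hence $A_1\le100$ on $[0,2t_0]$. Letting $N\to\infty$ we obtain
\begin{equation}\label{majorant}
\eps\sum_k\ell_k\,e^{|m|-2\eps n}|c_k(\eps^2t)|\le100
\qquad\text{for }|t|\le2t_0,\ \Re t\ge0 .
\end{equation}
This gives \eqref{coeff} with $\lambda_0=q/\eps$. It also gives
$|\psi^{q,\eps}|\le100|x_2|$ for $\Im x_1\ge2$ and $|x_2|\le q/\eps$.

\emph{Step 3: the limit $q\to\infty$.} Let $b_n$ be the limit of
$-\sum_mmc_{n,m}$. By \eqref{majorant}, $\psi^{q,\eps}$ converges to
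\[
\psi^\eps=-i\eps x_2\sum_{n\ge1}b_n(\eps^2t)e^{i\eps nx_1},
\]
locally uniformly on
$\cD'=\{|t|<2t_0,\ \Re t>0,\ \Im x_1>2,\ x_2\in\bC\}$, and
$|\psi^\eps|\le100|x_2|$ there. We multiply the limit of \eqref{recursion} by
$-m=-(m'+m'')$ and sum over $m$. Since $c_{n,m}$ is odd in $m$, only the terms
containing $m'm''$ remain. After symmetrization we find
\begin{equation}\label{PJ}
\dot b_n+n^2b_n=\frac1{2n}\sum_{j=1}^{n-1}(n-2j)^2b_jb_{n-j},\qquad b_n(0)=6 .
\end{equation}
This is the Fourier form of the Proudman--Johnson equation.

\emph{Step 4: the limit $\eps\to0$.} The coefficients in \eqref{PJ} are
nonnegative, and $\sum_{j=1}^{n-1}(n-2j)^2=n(n-1)(n-2)/3$. Since
\[
n^2-3n\le(n-1)(n-2)\le n^2,
\]
the sequence $6e^{-3nt}$ is a subsolution and the constant $6$ is a
supersolution.By induction on $n$,
\[
6e^{-3nt}\le b_n(t)\le6\qquad\text{for }t\ge0 .
\]
In particular $|b_n(\eps^2t)-6|\le18n\eps^2t$. Thus, at the points of $\cD'$ with
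real $t$,
\[
\psi^\eps=\frac{-6i\eps x_2\,e^{i\eps x_1}}{1-e^{i\eps x_1}}+O(\eps)
\longrightarrow\frac{6x_2}{x_1}.
\]
By Vitali's theorem, $\psi^\eps\to\psi^*$ locally uniformly on $\cD'$, together
with the derivatives. Apart from the variable $x_3$, the closure of $\cD$ is a
compact subset of $\cD'$. We conclude by choosing first $\eps$ small and then $q$
large.
\end{proof}

\subsection{An open set of real solutions}

\begin{theorem}\label{open_thm}
For all $\tau,r>0$ there exist $t_*\in(0,\tau)$ and a nonempty open set
$\cU\subset V$ such that, for every $v_0\in\cU$, the unforced strong solution exists
on $[0,t_*]$ and
\begin{equation}\label{lower}
\liminf_{K\to\infty}\frac1K\log E_K(v(t_*))\ge-r .
\end{equation}
Moreover, for every $\tau>0$ there is a finite $r$ for which $\cU$ can be taken
inside the unit ball of $V$.
\end{theorem}

\begin{proof}
\emph{Step 1: a real solution.} We fix $u$, $\eps$, $\lambda_0$ from Lemma
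\ref{onesided} and work on the torus of side $2\pi\lambda_0$. Let $e_1$ be the
first coordinate vector. For $L\ge6$ set
\[
u^+(t,x)=u(t,x+iLe_1),\qquad u^-(t,x)=\overline{u^+(\bar t,\bar x)} .
\]
Both fields solve the unforced equations. Let
$S=\{|t|\le2t_0,\ |\arg t|\le\pi/4\}$ and
\[
p(\kappa)=(L-3)|\kappa_1|+(2r_0+1)(|\kappa_2|+|\kappa_3|),
\]
where $\kappa_3=0$ if $d=2$. By \eqref{coeff}, $u^+$ and $u^-$ are bounded in
$X=X(S,1,p)$ uniformly in $L$. If $\kappa'$ is a frequency of $u^+$ and $\kappa''$ a
frequency of $u^-$, then $\kappa_1'\ge\eps$ and $\kappa_1''\le-\eps$. Hence
\[
p(\kappa'+\kappa'')\le p(\kappa')+p(\kappa'')-2\eps(L-3).
\]
Using this inequality in the proof of \eqref{bilinear}, we get
\[
\|\cB(u^+,u^-)+\cB(u^-,u^+)\|_X\le Ce^{-2\eps L}.
\]
We apply Lemma \ref{perturbation} at $u^++u^-$, with constants independent of
$L$. For large $L$, the solution $u^L$ with the real datum $u^+(0)+u^-(0)$
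belongs to $X$, and $\|u^L-u^+-u^-\|_X\le Ce^{-2\eps L}$.

For $(t,x)\in\cD$ we have $t\in S$ and
$|e^{i\kappa\cdot(x-iLe_1)}|\le e^{p(\kappa)-|\kappa|}$. So the norm of $X$ controls the
values at the points $(t,x-iLe_1)$, uniformly in $L$. At these points $u^+$ equals
$u(t,x)$, while $u^-$ equals $\overline{u(\bar t,\bar x+2iLe_1)}$, which tends to
zero as $L\to\infty$. Hence there is $L_0$ such that
\begin{equation}\label{close}
\sup_{(t,x)\in\cD}|u^L(t,x-iLe_1)-v^*(x)|\le2\delta_0/3\qquad\text{for }L\ge L_0 .
\end{equation}

\emph{Step 2: nearby solutions.} Let $L\ge L_0$ and let $\lambda$ be a positive
integer multiple of $\lambda_0$. Then $\lambda u^L(\lambda^2t,\lambda x)$ is a real
solution on $D$. We apply Lemma \ref{perturbation} at this solution, in the space
$X(\lambda^{-2}S,\theta,p/\lambda)$ with $\theta(s)=\min\{1,2\lambda^2s/t_0\}$. Since
$\theta(0)=0$, the lemma applies to all data $v_0$ in a small open ball
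$\cU\subset V$ centred at $\lambda u^L(0,\lambda\,\cdot)$. Let $v$ be the
corresponding solution, and set
\[
\tilde v(t,x)=\lambda^{-1}v(t/\lambda^2,x/\lambda),\qquad t_*=t_0/\lambda^2 .
\]
On $\cD$ we have $\theta(|t|/\lambda^2)=1$. By \eqref{close}, if the ball $\cU$ is
small enough, then $\tilde v(t,x-iLe_1)$ satisfies the hypotheses of Lemma
\ref{sideways}.

\emph{Step 3: the lower bound.} We follow the idea of Ostrowski's
overconvergence theorem. Fix $v_0\in\cU$ and write $E_K=E_K(v(t_*))$. In this step
$C$ may depend on everything except $K$. Let $F(z)=\tilde v_1(t_0,z,0,0)$. Let
$F_K$ be the entire function obtained in the same way from the modes $|k|\le K$
of $v(t_*)$. The coefficients $\hat v_k=\hat v_k(t_*)$ satisfy
$|\hat v_k|\le Ce^{-p(k)/\lambda}$. Therefore
\[
|F_K(z)|\le Ce^{K|\Im z|/\lambda}\ \text{ on }\bC,\qquad
|F(z)-F_K(z)|\le C\ \text{ for }|\Im z|\le L-4 .
\]
On the real line,
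\[
|F-F_K|\le C\sum_{|k|>K}|\hat v_k|\le CE_K^{1/4}\sum_k|\hat v_k|^{1/2}\le CE_K^{1/4}.
\]
Set $G(\zeta)=F(\Gamma(\zeta)-iL)$ and $G_K(\zeta)=F_K(\Gamma(\zeta)-iL)$. For
$|\zeta|\le1/10$ we have $|\Gamma(\zeta)-5i|\le3/5$. The three lines theorem gives
$|G-G_K|\le CE_K^{\alpha}$ on this disc, where $\alpha>0$ depends only on $L$. By
Lemma \ref{sideways}, $G$ extends to $|\zeta|<8$, and
\[
|G-G_K|\le Ce^{(L+5e^7)K/\lambda}\qquad\text{for }|\zeta|\le7 .
\]
By the three circles theorem there is an absolute constant $\alpha'>0$ such that
\[
\sup_{|\zeta|\le2\pi}|G-G_K|\le CE_K^{\alpha\alpha'}e^{(L+5e^7)K/\lambda}.
\]
Since $F_K$ is entire, $\int_0^{2\pi}G_K\Gamma'\dd\zeta=0$. By \eqref{period}, the
supremum on the left is then at least $1/5$, for every $K$. This proves
\eqref{lower} with $r=c(L)/\lambda$, where $c(L)=(L+5e^7)/(\alpha\alpha')$.

For the first assertion we take $L=L_0$ and $\lambda$ large. For the second we
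first fix $\lambda$ so that $t_*<\tau$. Then we take $L$ large and the ball $\cU$
small, noting that its centre tends to $0$ in $V$ as $L\to\infty$.
\end{proof}

\subsection{Forcing paths which produce a singularity}\label{goodcontrols}
Fix $R>0$, a datum $v_0\in V$ with $\|v_0\|_V\le R$, and $T\in(0,T_R]$. Let
$\cO\subset\mathcal C_T$ be the open set of forcing paths for which the strong
solution with datum $v_0$ exists on $[0,T]$. Let $\Phi(w)$ be the value of this
solution at time $T$, and set
\[
\phi_K(w)=\frac1K\log E_K(\Phi(w)),\qquad w\in\cO .
\]

\begin{proposition}\label{good}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item The connected component of $0$ in the open subset $\cO\cap\cL_T$ of $\cL_T$
contains a control $h$ with $\liminf_K\phi_K(h)>-\infty$.
\item For every $r>0$ there is $h\in\cO\cap\cL_T$ with $\liminf_K\phi_K(h)\ge-r$.
\end{enumerate}
\end{proposition}

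\begin{proof}
Let $v^0$ be the unforced solution on $[0,T]$. Take $t_*<T$ and $\cU$ as in
Theorem \ref{open_thm}, and pick $v^\sharp\in\cU$. We apply Proposition
\ref{control} with $\cK=v^0([0,T])$, $g=v^\sharp-v^0(T-t_*)$ and a small $\eta$. We
shift the controls $h_s$ to the interval $[T-t_*-\tau,T-t_*]$, and extend them
continuously by constants outside it. As $\eta\to0$, the state at time $T-t_*$
converges to
\[
(1-s)v^0(T-t_*)+sv^\sharp,
\]
uniformly in $s\in[0,1]$. For $s=1$ and small $\eta$ it belongs to $\cU$. This
proves (ii).

For (i), we take $\cU$ inside the unit ball and $t_*<\min\{T,T_{R'}\}$, where
$R'=C_R+2$. The state at time $T-t_*$ then has norm at most $R'$ for every $s$. By
Lemma \ref{local}, the whole curve of controls lies in $\cO$.
\end{proof}

\section{Analysis on the Wiener space}\label{wiener}

In the first two subsections we keep the notation of Subsection
\ref{goodcontrols}. The map $\Phi$ is holomorphic, and $E_K$ is the square of a
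seminorm. Hence $\phi_K$ is subharmonic, or identically $-\infty$, along every
holomorphic curve in $\cO$. On a set where $\Phi$ is bounded we have
$\phi_K\le C/K$, so that Lemma \ref{harnack} applies to $\phi_K-C/K$.

\subsection{A holomorphic deformation of the noise}
We want to join a control $h$ to typical paths of the noise. The curve
$\zeta\mapsto h+\zeta W$ is of no use, because its law is singular with respect to
that of $W$ for every real $\zeta\ne\pm1$. We multiply instead the coefficients
of $W$ by factors which tend to $1$ at small scales.

Let $s_{n,l}$ be the Schauder functions on $[0,1]$, that is, the primitives of the
orthonormal Haar functions. The level $n\ge0$ consists of at most $2^n$ functions,
bounded by $2^{-n/2}$ and with non-overlapping supports. Set $N_{j,n}=j2^{n+1}$.
For an array $\bx=(x_{j,n,l})$ we define
\begin{align*}
w[\bx](t)&=\sqrt T\sum_{j,n,l}x_{j,n,l}\,s_{n,l}(t/T)\,g_j,\\
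|\bx|_T&=\sqrt T\sum_{j,n}N_{j,n}^{1/4}\,2^{-n/2}\|g_j\|_{V^a}\max_l|x_{j,n,l}| .
\end{align*}
Clearly $\|w[\bx]\|_\infty\le|\bx|_T$.

Let $\gamma$ be the measure under which the $x_{j,n,l}$ are independent standard
Gaussian variables. By the L\'evy--Ciesielski construction, $w[\bx]$ has the law
of $W$ on $[0,T]$. The mean of $\max_l|x_{j,n,l}|$ is at most $C\sqrt{n+1}$, so
(H1) gives $\int|\bx|_T\dd\gamma\le C\sqrt T$. The terms of the series $|\bx|_T$ are
independent, and each of them is arbitrarily small with positive probability.
Therefore
\begin{equation}\label{balls}
\gamma(|\bx|_T>1)\le C\sqrt T,\qquad
\gamma(|\bx|_T<\delta)>0\quad\text{for every }\delta>0 .
\end{equation}
By (H2), every $h\in\cL_T$ can be written as $h=w[\bh]$. Here $\bh\in\ell^2$ vanishes
for $j>J$ and depends linearly and continuously on $h$, so that
$|\bh|_T\le C\|h\|_{\cL_T}$.

For $\zeta\in\Omega_*$ we define the array
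\[
\bx^\zeta=\big((1-N_{j,n}^{-\zeta})\,x_{j,n,l}\big).
\]

\begin{lemma}\label{deformation}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item If $|\bx|_T<\infty$, the map $\zeta\mapsto w[\bx^\zeta]$ is holomorphic from
$\Omega_*$ to $\mathcal C_T$. It vanishes at $\zeta=0$ and is bounded by $2|\bx|_T$.
\item For $s\in[1,2]$ we have $|\bx|_T\le2|\bx^s|_T$.
\item Let $h\in\cL_T$, and let $\gamma_h$ be the law of $\bh+\bx^s$ under the product
of $\gamma$ and of the Lebesgue measure on $s\in[1,2]$. Then $\gamma_h$ is
equivalent to $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\ge2$ we have $|1-N^{-\zeta}|\le2N^{1/4}$ on $\Omega_*$, and
$1/2\le1-N^{-s}\le1$ on $[1,2]$. This gives (i) and (ii). For fixed $s\in[1,2]$,
the entries of $\bh+\bx^s$ are independent Gaussian variables. Their means are
square summable, and their standard deviations are $1-N_{j,n}^{-s}$. Moreover
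\[
\sum_{j,n,l}N_{j,n}^{-2s}\le\sum_{j,n}j^{-2}2^{-n}<\infty .
\]
By Kakutani's theorem \cite[Chapter 2]{Bo}, their joint law is equivalent to
$\gamma$. Integration in $s$ gives (iii).
\end{proof}

We use (iii) in the following form: for a sequence of measurable sets $A_n$,
\begin{equation}\label{uniformac}
\liminf_n\gamma(A_n)>0\quad\text{if and only if}\quad\liminf_n\gamma_h(A_n)>0 .
\end{equation}

\subsection{Lower bounds on a short time interval}
By Lemma \ref{local}, the set $\cO$ contains the complex ball
$\{\|w\|_\infty\le10\}$, and $\Phi$ is bounded on this ball.

\begin{proposition}\label{short}
We have
\begin{equation}\label{tight}
\lim_{M\to\infty}\limsup_{K\to\infty}\,
\gamma\big(|\bx|_T\le1,\ \phi_K(w[\bx])\le-M\big)=0,
\end{equation}
and, for every $r>0$,
\begin{equation}\label{positive}
\liminf_{K\to\infty}\,\gamma\big(w[\bx]\in\cO,\ \phi_K(w[\bx])\ge-r\big)>0 .
\end{equation}
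\end{proposition}

\begin{proof}
We begin with \eqref{positive}. Let $h$ be given by Proposition \ref{good}(ii).
Choose $\delta>0$ such that the complex ball of centre $h$ and radius $2\delta$ lies
in $\cO$ and $\Phi$ is bounded on it. For $|\bx|_T<\delta$, the function
\[
\varphi(\zeta)=\phi_K\big(h+w[\bx^\zeta]\big)-C/K
\]
is subharmonic and nonpositive on $\Omega_*$. Its value at $0$ does not depend on
$\bx$, and is at least $-2r$ for large $K$. By Lemma \ref{harnack},
$\int_1^2|\varphi|\le2C_*r$. Hence $\varphi\ge-4C_*r$ on a subset of $[1,2]$ of
measure at least $1/2$. By Fubini's theorem, the set
\[
A_K=\{\bx:\ w[\bx]\in\cO,\ \phi_K(w[\bx])\ge-4C_*r\}
\]
satisfies $\gamma_h(A_K)\ge\frac12\gamma(|\bx|_T<\delta)$ for large $K$. From
\eqref{balls} and \eqref{uniformac} we get $\liminf_K\gamma(A_K)>0$. Since $C_*$ is
an absolute constant and $r$ is arbitrary, \eqref{positive} follows.

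Suppose now that \eqref{tight} fails. Then there is a sequence $K_n\to\infty$ such
that the sets
\[
A_n'=\{\bx:\ |\bx|_T\le1,\ \phi_{K_n}(w[\bx])\le-n\}
\]
satisfy $\liminf_n\gamma(A_n')>0$. We define
\[
\mathcal S=\{h\in\cO\cap\cL_T:\ \phi_{K_n}(h)\to-\infty\}.
\]

We first show that $\mathcal S$ contains a neighbourhood of $0$. Let $h\in\cL_T$ with
$|\bh|_T\le1$. By \eqref{uniformac}, there is $c>0$ such that $\gamma_h(A_n')>c$ for
large $n$. For each such $n$ we can therefore find $\bx_n$ such that
$\bh+\bx_n^s\in A_n'$ for a set of $s\in[1,2]$ of measure at least $c$. For these $s$
we have $|\bx_n^s|_T\le2$. Lemma \ref{deformation} then gives $|\bx_n|_T\le4$ and
\[
\|h+w[\bx_n^\zeta]\|_\infty\le9\qquad\text{for all }\zeta\in\Omega_* .
\]
So $\Phi$ is bounded along these curves, uniformly in $n$. Lemma \ref{harnack}
yields
\[
\phi_{K_n}(h)\le C/K_n-cn/C_*,
\]
and thus $h\in\mathcal S$.

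Next, let $\mathcal V\subset\cO\cap\cL_T$ be an open ball which contains an interior
point $h_1$ of $\mathcal S$. We claim that $\mathcal V\subset\mathcal S$. Given
$h\in\mathcal V$, the map
\[
\zeta\mapsto\Phi\big(h+\zeta(h_1-h)/2\big)
\]
is holomorphic and bounded on a domain containing $[0,2]$. For all real $\zeta$
close to $2$, the corresponding values of $\phi_{K_n}$ tend to $-\infty$. By Fatou's
lemma and Lemma \ref{harnack}, the same is true at $\zeta=0$. This proves the
claim.

The interior of $\mathcal S$ is therefore open and closed in $\cO\cap\cL_T$, and it
contains $0$. So it contains the connected component of $0$. This contradicts
Proposition \ref{good}(i).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{spectrum_thm}]
Fix $\eta\in(0,1)$. Since $t$ is regular, there is $R$ such that
$\bP(\|v(s)\|_V>R)\le\eta$ for all $s<t$ close enough to $t$. We choose such a time
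$s=t-T$ for which (WS) holds, $T\le T_R$ and $\gamma(|\bx|_T>1)\le\eta$. Let $\bx$ be
the array of Schauder coefficients of the increments of the $\beta_j$ on $[s,t]$.
It has law $\gamma$ and is independent of $v(s)$. By (WS), we have
$v(t)=\Phi(w[\bx])$ whenever $w[\bx]\in\cO$, where $\Phi$ and $\cO$ correspond to the
datum $v(s)$.

On the event $\{\|v(s)\|_V\le R,\ |\bx|_T\le1\}$, which has probability at least
$1-2\eta$, Lemma \ref{local} gives $\rho(v(t))\ge aT/2$. As $\eta$ is arbitrary,
$\rho(v(t))>0$ almost surely. Hence
\[
\liminf_K\bP\big(E_K(v(t))\le e^{-K/M}\big)\ge\bP\big(2\rho(v(t))>1/M\big)\to1
\]
as $M\to\infty$.

We now condition on $v(s)$ and use \eqref{tight}. By Fatou's lemma and dominated
convergence,
\[
\lim_{M\to\infty}\limsup_{K\to\infty}\bP\big(E_K(v(t))\le e^{-MK}\big)\le2\eta .
\]
The left hand side does not depend on $\eta$, so it vanishes. It is an upper
bound for $\bP(\rho(v(t))=\infty)$. This proves (i).

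In the same way, \eqref{positive} and Fatou's lemma on the event
$\{\|v(s)\|_V\le R\}$ give $\liminf_K\bP(E_K(v(t))\ge e^{-rK})>0$. With positive
probability, the inequality $E_K(v(t))\ge e^{-rK}$ therefore holds for infinitely
many $K$. On that event $\rho(v(t))\le r/2$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{law_thm}]
(i) For each $r$, the set $\{\rho\ge r\}$ is a Borel linear subspace of $H$. By the
zero--one law for such subspaces \cite[Section 2.5]{Bo}, $\rho$ is almost surely
constant under any Gaussian measure on $H$. Since $\rho$ is unchanged when
finitely many Fourier coefficients are modified, Kolmogorov's zero--one law gives
the same conclusion when the modes are independent. On the other hand, by
Theorem \ref{spectrum_thm}, $\rho(v(t))$ is almost surely positive and has
essential infimum zero. So it is not almost surely constant.

(ii) Under this assumption, $e^{t\Delta}v_0+z_W(t)$ belongs to $V^a$ for all $a>0$,
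$t>0$ and $v_0\in H$. So does the stationary solution of the linear equation.
Their laws are thus carried by $\{\rho=\infty\}$, while the law of $v(t)$ is carried
by $\{\rho<\infty\}$.

(iii) The means $\bE E_K$ are bounded. By Theorem \ref{spectrum_thm}(ii), for
every $r>0$ there is $c_r>0$ such that $\bE E_K\ge c_re^{-rK}$ for large $K$. This
gives the first limit. The second follows from the first, because
$\rho(v(t))>0$ almost surely. Finally, the Paley--Zygmund inequality gives
\[
\frac{(\bE E_K)^2}{\bE[E_K^2]}\le4\,\bP\big(E_K\ge\tfrac12\bE E_K\big),
\]
and the right hand side tends to zero by the second limit.
\end{proof}

\appendix
\section{Proof of Proposition \ref{control}}\label{appendix}

We use the method of Agrachev and Sarychev in the short time form of \cite{GHM},
keeping track of the parameter $s$. Let $\cG$ be the set of $g\in V$ for which the
statement holds for all $\cK$ and $\eta$. It is closed in $V$. It is also closed
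under addition: the states reached by a curve of controls from a compact set
form a compact set, so two curves can be concatenated. We have $\cE_Z\subset\cG$.
Indeed, for $g\in\cE_Z$ and $h_s(t)=stg/\tau$, we have $z_{h_s}=h_s+O(\tau)$, while
$\cB$ has norm $O(\tau^{1/4})$ on $C([0,\tau];V)$. It is enough to prove that
$\cE_k\subset\cG$ for every $k\ne0$.

\smallskip
\emph{Step 1: if $g$ is a trigonometric polynomial and $\bR g\subset\cG$, then
$-B(g,g)\in\cG$.} Let $g_s=\sqrt s\,g$. Write the unforced solution with datum
$v_0+\tau^{-1/2}g_s$ as $\tau^{-1/2}g_s+u$. The equation for $u$ on $[0,\tau]$ is
\begin{equation}\label{scaled}
u+\mathcal J_\tau u+\cB(u,u)=e^{t\Delta}v_0+\int_0^te^{(t-t')\Delta}
\Big(\frac{\Delta g_s}{\sqrt\tau}-\frac s\tau B(g,g)\Big)\dd t',
\end{equation}
where
\[
\mathcal J_\tau u(t)=\tau^{-1/2}\int_0^te^{(t-t')\Delta}\tilde B(g_s,u(t'))\dd t' .
\]
We have $\|e^{t\Delta}\tilde B(g_s,u)\|_V\le Ct^{-1/2}\|u\|_V$. After rescaling time
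by $\tau$, the norm of the kernel of $\mathcal J_\tau$ is at most $C(t-t')^{-1/2}$ on
$[0,1]$. Hence $\mathcal J_\tau$ and $(1+\mathcal J_\tau)^{-1}$ are bounded on
$C([0,\tau];V)$, uniformly in $\tau$ and $s$.

Let $\bar u(t)=v_0-(st/\tau)B(g,g)$. If $v_0$ is smooth, then
$\mathcal J_\tau\bar u=O(\tau^{1/2})$. By density, $\mathcal J_\tau\bar u\to0$ as
$\tau\to0$, uniformly for $v_0\in\cK$ and $s\in[0,1]$. Thus $\bar u$ solves
\eqref{scaled} up to an error which tends to zero uniformly. Since $\cB$ has norm
$O(\tau^{1/4})$, the contraction principle shows that $u$ exists for small $\tau$
and that
\[
u(\tau)\to v_0-sB(g,g),\qquad\text{uniformly for }v_0\in\cK,\ s\in[0,1].
\]

We now fix a small $\tau$ and concatenate three stages. First we use the curve of
controls associated with $\tau^{-1/2}g$, at the parameter $\sqrt s$. Then we apply
no force for a time $\tau$. Finally we use the curve associated with
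$-\tau^{-1/2}g$, again at the parameter $\sqrt s$. By Lemma \ref{perturbation} and
compactness, if the first and the last stage are accurate enough, the solution
exists throughout and ends close to $v_0-sB(g,g)$. This proves the claim.

\smallskip
\emph{Step 2: if $\cE_k,\cE_j\subset\cG$, where $k$ and $j$ are not parallel and
$|k|\ne|j|$, then $\cE_{k+j}\subset\cG$.} The form $B$ vanishes on
$\cE_k\times\cE_k$ and on $\cE_j\times\cE_j$. We apply Step 1 to $g'\pm g''$, with
$g'\in\cE_k$ and $g''\in\cE_j$. It shows that $\cG$ contains the real span of
$\tilde B(\cE_k,\cE_j)$. Let $\perp$ denote a rotation by a right angle in the plane
of $k$ and $j$, and let $\sigma=k^\perp\cdot j\ne0$. When $d=3$, let $\mathbf n$ be a
unit normal to this plane. We compute
\begin{align*}
\tilde B(k^\perp e^{ik\cdot x},j^\perp e^{ij\cdot x})
&=i\sigma\,\frac{|j|^2-|k|^2}{|k+j|^2}\,(k+j)^\perp e^{i(k+j)\cdot x},\\
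\tilde B(\mathbf n\,e^{ik\cdot x},j^\perp e^{ij\cdot x})
&=-i\sigma\,\mathbf n\,e^{i(k+j)\cdot x}.
\end{align*}
The real and imaginary parts of these fields span $\cE_{k+j}$.

\smallskip
\emph{Step 3: every frequency is reached} (for $d=2$ see \cite{HM}). Let
$Z^*=\{k:\cE_k\subset\cG\}$. For $j\in Z$, we call the step from $k$ to $k+j$
admissible if $k$ and $j$ are not parallel and $|k|\ne|j|$. The set $Z^*$ contains
$Z$ and is stable under admissible steps.

By (H2) there are non-parallel $k,j\in Z$ with $|k|>|j|$ and $k\cdot j\ge0$. Then
$k+nj\in Z^*$ for all $n\ge0$, so $Z^*$ is unbounded. When $|k|$ is large, every step
$j\in Z$ from $k$ is either admissible or the composition of three admissible
steps $j',j,-j'$, where $j'\in Z$ is not parallel to $j$. As $Z$ generates $\bZ^d$, we
can pass from any sufficiently distant point to each of its nearest neighbours.
Hence $Z^*$ contains all lattice points outside a cube.

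Finally, given $k\ne0$, choose $j\in Z$ not parallel to $k$ and with $k\cdot j\ge0$.
Then $k+nj\in Z^*$ for large $n$, and the step $-j$ from $k+nj$ is admissible for
every $n\ge1$. Hence $k\in Z^*$. \qed

\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev, A.~Sarychev,
\emph{Controllability of 2D Euler and Navier--Stokes equations by degenerate
forcing}, Comm. Math. Phys. 265 (2006).

\bibitem{BFPRT} C.~Bardos, U.~Frisch, W.~Pauls, S.~S.~Ray, E.~S.~Titi,
\emph{Entire solutions of hydrodynamical equations with exponential
dissipation}, Comm. Math. Phys. 293 (2010).

\bibitem{Bo} V.~I.~Bogachev, \emph{Gaussian measures},
American Mathematical Society, 1998.

\bibitem{BKL} J.~Bricmont, A.~Kupiainen, R.~Lefevere,
\emph{Probabilistic estimates for the two-dimensional stochastic Navier--Stokes
equations}, J. Stat. Phys. 100 (2000).

\bibitem{CHT} J.~Coe, M.~Hairer, L.~Tolomeo,
\emph{Quasi-Gaussianity of the 2D stochastic Navier--Stokes equations},
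arXiv:2510.13460.

\bibitem{DR} A.~Debussche, M.~Romito,
\emph{Existence of densities for the 3D Navier--Stokes equations driven by
Gaussian noise}, Probab. Theory Related Fields 158 (2014).

\bibitem{FZ} B.~Ferrario, M.~Zanella,
\emph{Absolute continuity of the law for the two dimensional stochastic
Navier--Stokes equations}, arXiv:1702.01597.

\bibitem{FT} C.~Foias, R.~Temam,
\emph{Gevrey class regularity for the solutions of the Navier--Stokes
equations}, J. Funct. Anal. 87 (1989).

\bibitem{Fr} U.~Frisch, \emph{Turbulence: the legacy of A.~N.~Kolmogorov},
Cambridge University Press, 1995.

\bibitem{FM} U.~Frisch, R.~Morf,
\emph{Intermittency in nonlinear dynamics and singularities at complex times},
Phys. Rev. A 23 (1981).

\bibitem{GHM} N.~Glatt-Holtz, D.~Herzog, J.~C.~Mattingly,
\emph{Scaling and saturation in infinite-dimensional control problems with
applications to stochastic partial differential equations}, Ann. PDE 4 (2018).

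\bibitem{HM} M.~Hairer, J.~C.~Mattingly,
\emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic
forcing}, Ann. of Math. 164 (2006).

\bibitem{K59} R.~H.~Kraichnan,
\emph{The structure of isotropic turbulence at very high Reynolds numbers},
J. Fluid Mech. 5 (1959).

\bibitem{K67} R.~H.~Kraichnan,
\emph{Intermittency in the very small scales of turbulence},
Phys. Fluids 10 (1967).

\bibitem{LS} D.~Li, Ya.~G.~Sinai,
\emph{Blow ups of complex solutions of the 3D Navier--Stokes system and
renormalization group method}, J. Eur. Math. Soc. 10 (2008).

\bibitem{Ma} J.~C.~Mattingly,
\emph{The dissipative scale of the stochastics Navier--Stokes equation:
regularization and analyticity}, J. Stat. Phys. 108 (2002).

\bibitem{MP} J.~C.~Mattingly, \'E.~Pardoux,
\emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation},
Comm. Pure Appl. Math. 59 (2006).

\bibitem{MS} J.~C.~Mattingly, T.~Suidan,
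\emph{The small scales of the stochastic Navier--Stokes equations under rough
forcing}, J. Stat. Phys. 118 (2005).

\bibitem{NT} N.~Nikov, L.~Tolomeo,
\emph{Gaussian measures under the Navier--Stokes and heat flows are mutually
singular}, arXiv:2610.23591.

\bibitem{PMFB} W.~Pauls, T.~Matsumoto, U.~Frisch, J.~Bec,
\emph{Nature of complex singularities for the 2D Euler equation},
Physica D 219 (2006).

\bibitem{Ro} M.~Romito,
\emph{An almost sure energy inequality for Markov solutions to the 3D
Navier--Stokes equations}, arXiv:0902.1407.

\bibitem{Se} J.~Serrin,
\emph{The initial value problem for the Navier--Stokes equations},
in Nonlinear Problems, University of Wisconsin Press, 1963.

\bibitem{Sh} A.~Shirikyan,
\emph{Approximate controllability of three-dimensional Navier--Stokes
equations}, Comm. Math. Phys. 266 (2006).

\bibitem{Wa} C.~Wagschal, \emph{Le probl\`eme de Goursat non lin\'eaire},
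J. Math. Pures Appl. 58 (1979).

\end{thebibliography}

\end{document}
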